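\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{intro}{Theorem}
\newtheorem{prop}{Proposition}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Ql}{\overline{\mathbf{Q}}_l}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\title{Even orthogonal groups, the Ramanujan conjecture, and weight-monodromy for Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent Throughout, $F$ denotes a totally real number field. Blasius \cite{Bl} solved two problems for $GL(2)$ over $F$ and its inner forms: the Ramanujan Conjecture, at every finite place, for cohomological cusp forms, and the Weight-Monodromy Conjecture (WMC) for the associated Shimura varieties. We treat the same problems for all the classical groups. The case which requires a new method is that of the even orthogonal groups.

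For $a\in\frac12\Z$, let $I(a)$ be the representation of $W_\R$ induced from the character $(z/\bar z)^a$ of $\C^*$. Call a cuspidal representation $\Pi$ of $GL(2n,\A_F)$ {\em almost regular} if it is self-dual and its parameter at each real place has the form
$$I(a_1)\oplus\cdots\oplus I(a_n),\qquad a_1>\cdots>a_n\geq 0,\quad a_i\in\Z .$$
These are the parameters of the discrete series of $SO(2n)$.

\begin{intro}
An almost regular cuspidal representation of $GL(2n,\A_F)$ is tempered at every finite place.
\end{intro}

If $a_n>0$ at every real place, this belongs to the regular case, which was settled in work of Clozel, Harris and Taylor, Taylor and Yoshida, Shin, and Caraiani (see \cite{HT}, \cite{TY}, \cite{Sh1}, \cite{Ca}). If $a_n=0$, the weight $0$ is repeated, and the unitary Shimura varieties used by those authors no longer carry $\Pi$ in their \'etale cohomology. This case cannot be avoided, because constant coefficients correspond to $(a_i)=(n-1,\dots,1,0)$. Galois representations for such $\Pi$ have been constructed by congruences (\cite{GK}, \cite{KS}). Temperedness at almost all places has been deduced in some cases from zeta functions at the good primes (see \cite{Zh} for $F=\Q$). Neither method controls the monodromy operator.

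Say that a Shimura datum $(G,X)$ of abelian type is {\em classical} if $G^{der}$ is a central quotient of a product of groups $\Res_{F_i/\Q}G_i$, where each $G_i$ is an inner form of a quasi-split special unitary, symplectic or special orthogonal group. Every PEL datum is classical. So is every adjoint datum of abelian type, and so is the datum attached to $SO(V)$ for a quadratic space $V$ over $F$.

\begin{intro}
Let $Sh_K$ be a Shimura variety attached to a classical datum, at any neat level $K$. Then WMC holds, in every degree and at every finite place prime to $l$, for the $l$-adic intersection cohomology of its Baily-Borel compactification.
\end{intro}

\noindent{\bf Remarks.}

\noindent 1. If $Sh_K$ is proper, this is WMC for its ordinary cohomology. There is no condition on the residue characteristic, or on the ramification of the group or the level. It follows that the local $L$-factors at the bad places are determined by the semisimple ones (cf.\ \cite{Ra}).

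\noindent 2. Earlier cases include the quaternionic varieties \cite{Bl} and the varieties of Harris and Taylor \cite{TY}. In types $A$, $B$ and $C$, the reduction of Section 5 needs only the regular case. In type $D$ it needs the next theorem, which is the central result of the paper.

\begin{intro}
Let $\Pi$ be almost regular, and fix an isomorphism $\Ql\cong\C$. There is a semisimple $l$-adic representation $\rho_\Pi$ of $Gal(\overline F/F)$ with the following property. At each finite place $v\nmid l$, it is pure of weight $0$, and its Frobenius semisimple Weil-Deligne representation, monodromy included, is the Langlands parameter $\rec(\Pi_v)$.
\end{intro}

We realize a representation made from $\rho_\Pi$ in the middle cohomology of a compact orthogonal Shimura variety $Y$. No integral model of $Y$ is used, and no points are counted at a bad prime. Purity comes from three observations.

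\medskip\noindent A. On an affinoid, one of the two inequalities which make up WMC holds for the middle cohomology with compact supports, under a mild hypothesis. This follows from the local weight-monodromy theorem of Hansen and Zavyalov \cite{HZ} and Artin vanishing.

\medskip\noindent B. The Hodge-Tate period map of $Y$ takes values in a product of quadrics. Remove a smooth hyperplane section from each quadric. The part of the tower over what remains is exhausted by affinoids. Each hyperplane section is a flag variety for an odd orthogonal subgroup $H$. By the theory of Igusa stacks \cite{DHKZ}, the Galois action on the cohomology over it is governed by the Fargues-Scholze parameters of $H$.

\medskip\noindent C. By the local Gross-Prasad theorem, one fixed representation of the large group has arbitrarily ramified principal series of $H$ as quotients. We project to a very ramified Bernstein component of $H$. The cohomology over the hyperplane sections then becomes too ramified to interact with $\rho_\Pi$, and so A applies.

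\medskip Our use of two non-compact real places comes from \cite{Bl} and \cite{Ca}, and our use of an auxiliary endoscopic summand from \cite{BR} and \cite{Sh1}. We rely on Arthur's classification \cite{Ar3}, whose outstanding hypotheses are supplied by \cite{AGIKMS} and \cite{HD}.

We do not treat the places above $l$, the exceptional Shimura varieties, or the finite covers of orthogonal Shimura varieties which arise from spin groups. We prove nothing about Hilbert modular forms of partial weight one, which were also left open in \cite{Bl}.

\section{Background}

\subsection{Slopes.}

We write $\Gamma_L$ for the absolute Galois group of a field $L$. Cohomology has coefficients in $\Ql$ unless others are indicated. Let $E$ be a finite extension of $\Q_p$, $p\neq l$, with residue field of order $q$.

Given $\iota:\Ql\cong\C$, the {\em weight} of $\alpha\in\Ql^*$ is $2\log_q|\iota\alpha|$. Let $M$ be an $l$-adic representation of $\Gamma_E$. Its Frobenius semisimple Weil-Deligne representation is a sum of indecomposable blocks. On a block where $N^j\neq0=N^{j+1}$, the weights of a geometric Frobenius are $s-j,s-j+2,\dots,s+j$ for some real number $s$. We call $s$ the {\em slope} of the block. Assertions about slopes are meant for every $\iota$.

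We say that $M$ is {\em pure of weight $w$} if all its slopes equal $w$. WMC says that cohomology in degree $j$ is pure of weight $j$. Slopes do not change under finite extension of $E$. They change sign under duality and add under tensor products.

\begin{prop}\label{slopes}
$M$ has slopes $\leq w$ if and only if $\ker N^{j+1}$ has weights $\leq w+j$ for every $j\geq0$. Hence this property passes to subrepresentations and to extensions.
\end{prop}

\pf On a block of slope $s$ with $N^k\ne0=N^{k+1}$, the largest weight of $\ker N^{j+1}$ is $s-k+2\min(j,k)$. This is at most $s+j$, with equality for $j=k$. The second assertion follows because kernels are left exact. \epf

By duality, the property of having slopes $\geq w$ passes to quotients and to extensions. In particular, an extension of pure representations of weight $w$ is pure of weight $w$, which is Proposition 3 of \cite{Bl}.

\subsection{Global representations.}

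\begin{prop}\label{global}
Let $X$ be smooth and projective over a number field $L$, and let $M$ be a $\Gamma_L$-subquotient of $H^j(X_{\overline L})$. Fix a finite place prime to $l$.

(i) The mean of the slopes of $M$, weighted by dimension, is $j$.

(ii) If the slopes of $M$ are $\leq j$, then every irreducible $\Gamma_L$-subquotient of $M$ is pure of weight $j$ at this place.
\end{prop}

\pf The character $\det M$ is Hodge-Tate, so it comes from an algebraic Hecke character. Its weight is therefore the same at all finite places prime to $l$. At the good places the weight is $j\dim M$, which gives (i).

In (ii), Proposition \ref{slopes} and (i) show that $M$ and its $\Gamma_L$-subrepresentations are pure of weight $j$. A quotient of one of these has slopes $\geq j$, so it is pure by (i). \epf

\subsection{Affinoids.}

Let $C$ be a completed algebraic closure of $E$. We use the following theorem of Hansen and Zavyalov (\cite{HZ}, \S1.4). Let $\mathfrak X$ be an admissible formal $\mathcal O_E$-scheme whose generic fibre has an \'etale map to the closed unit polydisc $\mathbf B^d$. Then the $j$-th graded piece of the monodromy filtration on the perverse sheaf $R\Psi_{\mathfrak X}\Ql[d]$ is pure of weight $d+j$.

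\begin{prop}\label{affinoid}
Let $X$ be a smooth affinoid of dimension $d$ over $E$ such that $\Omega^1_X$ is stably free. Then $H^d_c(X_C)$ has slopes $\leq d$.
\end{prop}

\pf Choose a closed immersion $X\subset\mathbf B^{d+c}$. After increasing $c$, we may assume that the normal bundle is free. Lift a basis of it to vectors $\nu_1,\dots,\nu_c\in\mathcal O(X)^{d+c}$. For small $\epsilon\in E^*$, the map
$$X\times\mathbf B^c\to\mathbf B^{d+c},\qquad (x,t)\mapsto x+\epsilon\sum t_i\nu_i(x)$$
is \'etale. Put $\mathfrak X=\mathrm{Spf}\,\mathcal O(X)^\circ$. The theorem just quoted applies to $\mathfrak X\times\widehat{\A}^c$. By smooth base change, its conclusion also holds for $\Psi=R\Psi_{\mathfrak X}\Ql[d]$.

The perverse sheaf $\ker(N^{j+1}|\Psi)$ lies in the $j$-th step of the monodromy filtration, so it has weights $\leq d+j$. By \cite{Hu}, 5.7, we have $H^d_c(X_C)=H^0_c(\mathfrak X_{\bar s},\Psi)$. The special fibre $\mathfrak X_{\bar s}$ is affine, so $H^0_c$ is left exact on perverse sheaves by Artin vanishing. Thus
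$$\ker\big(N^{j+1}\,|\,H^d_c(X_C)\big)=H^0_c\big(\mathfrak X_{\bar s},\ker(N^{j+1}|\Psi)\big).$$
By Deligne's theorem, the right side has weights $\leq d+j$. Now apply Proposition \ref{slopes}. \epf

\section{Automorphic forms}

We fix an identification of $\Ql$ with $\C$ in order to compare Galois representations with automorphic ones.

\subsection{Known results.}\label{known}

{\bf The regular case} (\cite{BLGGT}, Theorem 2.1.1, and \cite{Ca}). Let $\Sigma$ be a cuspidal representation of a general linear group over a totally real (resp.\ CM) field. Suppose that a twist of $\Sigma$ by a power of $|\det|$ is self-dual (resp.\ conjugate self-dual). Suppose also that each of its infinitesimal characters consists of distinct integers. Then there is a semisimple Galois representation which matches $\rec(\Sigma_v)$ at all finite $v\nmid l$, and it is pure of one weight at all these places.

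\medskip\noindent{\bf The multiplicity formula} (\cite{Ar3}, \cite{Ta}). Let $V$ be an even-dimensional quadratic space over a totally real field. Suppose that $SO(V)$ is quasi-split at all finite places and has discrete series at all real places.

A discrete automorphic representation of $SO(V)$ with the infinitesimal character of an algebraic representation has an Arthur parameter $\psi$, and its components lie in the local packets of $\psi$. Conversely, let $\psi$ be a sum of distinct cuspidal representations of orthogonal type. Suppose that its determinant is the discriminant character of $V$, and that its real parameters are those of discrete series. Then a member $\otimes\pi_w$ of the global packet is automorphic if the product of the characters attached to the $\pi_w$ is trivial on the centralizer of $\psi$. Both statements hold up to the action of $O(V_w)$ on each component.

An almost regular $\Pi$ is of orthogonal type, since its real parameters are not symplectic (\cite{Ar3}, Theorem 1.4.2).

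\medskip\noindent{\bf Quadratic spaces.} Let $\eta$ be an idele class character of $F$ with $\eta^2=1$ and $\eta_u(-1)=(-1)^m$ at each real place $u$. Let $V_0$ be a quasi-split space of dimension $2m$ with discriminant character $\eta$. Let $F'/F$ be a totally real quadratic extension. For each $u$, choose one of the signatures $(2m,0)$ and $(2m-2,2)$.

Then there is a space $V$ over $F'$ which agrees with $V_0\otimes F'$ at all finite places and has the chosen signature at both places above each $u$. Indeed, the determinant of $V_0$ is totally positive, and the Hasse invariants are altered in pairs. We say that such a $V$ is {\em obtained from $V_0$}.

\subsection{Galois representations.}

The following is a standard argument by congruences (cf.\ \cite{KS}). We include it because we need the result at all places.

\begin{prop}\label{congr}
Let $\Pi$ be almost regular. There is a semisimple representation $\rho_\Pi$ of $\Gamma_F$ such that $\tr\,\rho_\Pi(\sigma)=\tr\,\rec(\Pi_v)(\sigma)$ for all $v\nmid l$ and all $\sigma\in W_{F_v}$.
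\end{prop}

\pf For $n=1$, $\Pi$ is induced from an algebraic Hecke character, so let $n\geq2$. By the patching lemma \cite{So}, it is enough to treat the base change of $\Pi$ to each totally real quadratic extension over which it stays cuspidal. By \ref{known}, we may thus assume that $\Pi$ is the parameter of an automorphic representation $\pi$ of $SO(V)$, with $V$ totally definite and quasi-split at all finite places. Let $\xi$ be the weight of $\pi$.

Let $\mathcal O$ be the ring of integers in a large finite extension of $\Q_l$. For $\sigma\in W_{F_v}$, let $z_\sigma$ be the excursion operator of \cite{FS} attached to the trace of $\sigma$ in the standard representation. It lies in the Bernstein centre over $\mathcal O$. On an automorphic representation with Arthur parameter $\psi$, it acts by the trace of $\sigma$ on the Langlands parameter attached to $\psi_v$. This follows from two facts. The Fargues-Scholze correspondence is the semisimplification of Arthur's (\cite{DHKZ}, \S1.3), and all members of an Arthur packet have the same semisimple parameter \cite{Mo}.

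Let $S(K,\xi)$ be the $\mathcal O$-module of algebraic modular forms of level $K$ and weight $\xi$. Choose a second weight $\xi'$ for which $a_n>0$ at every real place. The $z_\sigma$ generate a reduced algebra of endomorphisms of $S(K,\xi')$. By the regular case and the Chebotarev theorem, $\sigma\mapsto z_\sigma$ extends to a continuous pseudocharacter of dimension $2n$ with values in this algebra.

Given $k$, take $K$ so small at $l$ that both $S(K,\xi)/l^k$ and $S(K,\xi')/l^k$ are sums of copies of $S(K,\mathcal O/l^k)$. Every polynomial relation among the $z_\sigma$ in weight $\xi'$ then holds modulo $l^k$ for their eigenvalues on $\pi$. So these eigenvalues extend to a continuous pseudocharacter modulo $l^k$, for every $k$. The limit is the trace of the required representation. \epf

\subsection{Large representations.}\label{largesec}

Let $V=V'\oplus Ey$ be an orthogonal sum of quadratic spaces over $E$, with $V'$ split of dimension $2m-1$. Put $H=SO(V')$. For a character $\chi$ of $E^*$ of finite order with $\chi^2\neq1$, let $\sigma(\chi)$ be the principal series of $H(E)$ unitarily induced from $\chi\otimes\cdots\otimes\chi$. It is irreducible.

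We call an irreducible representation $\pi$ of $SO(V)(E)$ {\em large} if $\Hom_{H(E)}(\pi,\sigma(\chi))\neq0$ for all such $\chi$. This property is invariant under $O(V)$, since the reflection in $y$ centralizes $H$.

\begin{prop}\label{large}
Let $\phi$ be a Langlands parameter for $SO(V)$ whose slopes, in the standard representation over $\C$, lie in the open interval $(-1,1)$. Then the packet of $\phi$ contains a large representation.
\end{prop}

\pf The hypothesis implies that $L(s,\mathrm{Ad}\,\phi)$ is regular at $s=1$, that is, $\phi$ is generic. For generic parameters the standard modules are irreducible and the local Gross-Prasad conjecture holds \cite{MW}. Thus exactly one member $\pi$ of the packet has $\Hom_{H(E)}(\pi,\sigma(\chi))\neq0$, and it is determined by the character of \cite{GGP}, \S6.

The parameter of $\sigma(\chi)$ is $A\oplus A^\vee$, with $A=\chi^{\oplus(m-1)}$. On an even-dimensional orthogonal summand $\phi_1$ of $\phi$, that character takes the value
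$$\epsilon\big(\phi_1\otimes(A\oplus A^\vee)\big)\,\det\phi_1(-1)^{m-1}=\det A(-1)^{\dim\phi_1}=1.$$
Hence $\pi$ does not depend on $\chi$. \epf

\section{Orthogonal Shimura varieties at a bad place}

\subsection{The period map.}\label{setup}

Let $F'$ be totally real of degree at least $3$, and let $V$ be a quadratic space over $F'$ of dimension $2m\geq6$. Suppose that $V$ has signature $(2m-2,2)$ at two real embeddings $\tau_1,\tau_2$ and is positive definite at the others. The group $G=\Res_{F'/\Q}SO(V)$ has a Shimura datum of abelian type. The varieties $Y_K$ are projective of dimension $d=4m-4$.

Fix an embedding $\overline\Q\subset\overline\Q_p$ with $p\ne l$. We make two assumptions.
\begin{enumerate}
\item The embeddings $\tau_1$ and $\tau_2$ induce distinct places $v_1,v_2$ of $F'$, and they identify the two completions with the same field $E\subset\overline\Q_p$.
\item We have $V_{v_i}=V_i'\oplus Ey_i$ as in \ref{largesec}.
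\end{enumerate}
Put $G_i=SO(V_{v_i})$ and $H_i=SO(V_i')$. Let $Q_i$ be the quadric of isotropic lines in $V_{v_i}$, and let $Z_i\subset Q_i$ be the quadric of isotropic lines in $V_i'$. Put
$$U_i=Q_i\setminus Z_i,\qquad \Fl=Q_1\times Q_2,\qquad U=U_1\times U_2 .$$
Each $U_i$ is a smooth affine quadric, homogeneous under $H_i$. In particular, the tangent bundle of $U$ is stably free.

Fix a small level $K^p$, and let $Y_\infty$ be the limit over $K_p$ of the $Y_{K^pK_p}$, regarded as a diamond over $E$. The Hodge-Tate period map $\pi_{HT}:Y_\infty\to\Fl$ is equivariant for $G(\Q_p)$ and invariant under the Hecke correspondences away from $p$. If $A\subset\Fl$ is a quasi-compact open subset stable under $K_p$, then $\pi_{HT}^{-1}(A)$ descends to a quasi-compact open subset $Y_K(A)$ of $Y_K$.

For a Zariski open subset $\Omega$ of $\Fl$, put
$$\HH^j(\Omega)=\varinjlim_{A\subset\Omega,\ K_p}H^j_c\big(Y_K(A)_C\big).$$
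Thus $\HH^j(\Fl)=\varinjlim H^j(Y_{K,C})$. These groups satisfy Mayer-Vietoris. They carry commuting actions of $\Gamma_E$, of the Hecke operators away from $p$, and of the stabilizer of $\Omega$ in $G(\Q_p)$. The last action is smooth.

\subsection{The complement of the hyperplane sections.}

Choose generators $h_j$ of the affine ring of $U$, and let $A_k\subset U$ be the affinoid on which all $|p^kh_j|\leq1$. The $A_k$ exhaust $U$.

\begin{prop}\label{cover}
After a finite extension of $E$, each $Y_K(A_k)$ has a finite \'etale cover by an affinoid with stably free $\Omega^1$. Consequently, every finite-dimensional $\Gamma_E$-submodule of $\HH^d(U)$ has slopes $\leq d$.
\end{prop}

\pf The plan is to place $U$ in a big cell of a Siegel flag variety, where Scholze's results apply.

By \cite{De}, 2.3.10, there is a datum of Hodge type $\widetilde G\subset GSp(W)$ with derived group $\Res_{F'/\Q}Spin(V)$ and with the same adjoint datum as $G$. In that construction, $W_C$ is an orthogonal sum $\bigoplus_\tau W_\tau$ over the embeddings of $F'$. Here $W_\tau$ is a multiple of the full spin representation $S_\tau=S_\tau^+\oplus S_\tau^-$ of the factor indexed by $\tau$. Each $x=(x_1,x_2)\in\Fl(C)$ defines a Lagrangian $\Fil_x=\bigoplus\Fil_{x,\tau}$ in $W_C$.

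Let $\widetilde H\subset\widetilde G_{\Q_p}$ be the product of the groups $\Res_{E/\Q_p}Spin(V_i')$, and fix $x\in U(C)$. We claim that some endomorphism $a$ of $W_C$ which commutes with $\widetilde H$ induces an isomorphism $\Fil_x\to W_C/\Fil_x$. We define $a$ on each $W_\tau$.

If $\tau\neq\tau_1,\tau_2$, then $\Fil_{x,\tau}$ is an $\widetilde H$-submodule of half the dimension in the isotypic $\widetilde H$-module $W_\tau$. It is therefore isomorphic to a complement, and we let $a$ exchange the two.

If $\tau=\tau_i$, then $\Fil_{x,\tau}$ is the image, and also the kernel, of Clifford multiplication by $x_i$. We let $a$ be Clifford multiplication by $y_i$. This works because $x_iy_ix_i=\langle x_i,y_i\rangle x_i$ and $\langle x_i,y_i\rangle\neq0$. The claim is proved.

The condition on $a$ is Zariski open in a linear space defined over $\Q_p$, so we may take $a$ to be $\Q_p$-rational. The determinant of $a:\Fil\to W/\Fil$ is an $\widetilde H$-invariant section $\delta$ of an ample line bundle on $\Fl$. It has no zero on the orbit $U$. Its divisor is ample, so it contains both components of $\Fl\setminus U$. Hence $U=\{\delta\neq0\}$.

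Now embed $\widetilde G$ in $GSp(W\otimes\Q^4)$, using a positive definite form on $\Q^4$ which is split over $\Q_p$. We may write $W\otimes\Q_p^4=W_{\Q_p}^2\oplus(W_{\Q_p}^2)^\vee$. On $W_{\Q_p}^2$, consider the symmetric bilinear form
$$\big((w_1,w_2),(w_1',w_2')\big)\mapsto\langle aw_1,w_2'\rangle+\langle aw_1',w_2\rangle .$$
Its graph is a $\Q_p$-rational Lagrangian. This Lagrangian is transverse to $\Fil_x^4$ exactly when the form is non-degenerate on $\Fil_x^2$, that is, when $\delta(x)\neq0$. So $U$ is the intersection of $\Fl$ with a $\Q_p$-rational big cell of the Lagrangian Grassmannian. For a suitable symplectic basis, $A_k$ is a Weierstrass domain in the intersection of $\Fl$ with the unit polydisc of that cell.

By \cite{Sc1}, Theorem IV.1.1, the preimage of $A_k$ in the tower for $\widetilde G$ is affinoid perfectoid. It is the limit of affinoids at finite level, whose rings have dense union in its ring. By \cite{CS}, Theorem 2.1.3, automorphic vector bundles pull back, at infinite level, to homogeneous bundles from $\Fl$. For $\Omega^1$ one obtains the tangent bundle of $\Fl$, which is stably free on $U$. By approximating a basis, we see that $\Omega^1$ is stably free on one of the affinoids at finite level. This affinoid and the basis descend to a finite extension of $E$.

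The period maps for $G$ and $\widetilde G$ both factor through the adjoint Shimura variety. Finitely many translates of the variety for $\widetilde G$ by elements of $G^{ad}(\A_f)$ cover its components. Such a translation only replaces the $y_i$ by other non-isotropic vectors, so the argument above applies to each translate. Taking fibre products with $Y_K(A_k)$ gives the required cover.

The cohomology of $Y_K(A_k)$ is a direct summand of that of the cover. So $H^d_c(Y_K(A_k)_C)$ has slopes $\leq d$ by Proposition \ref{affinoid}. A finite-dimensional submodule of the direct limit lifts to one of its terms, compatibly with $N$ and with a Frobenius element. Proposition \ref{slopes} finishes the proof. \epf

\subsection{The hyperplane sections.}\label{hyp}

Let $\pi_i$ be an irreducible representation of $G_i(E)$, and let $e_i$ be the idempotent of its Bernstein component. Let $P$ be an open subgroup of wild inertia which is normal in $\Gamma_E$. We take $P$ so small that it acts trivially on the standard representations of the Fargues-Scholze parameters of $\pi_1$ and $\pi_2$.

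By local class field theory, the image of $P$ in $E^*$ is open in $\mathcal O_E^*$. Choose $\gamma\in P$ whose image has infinite order. Choose characters $\chi_1,\chi_2$ of $E^*$ of finite order such that $\chi_1(\gamma)$ has order $p^2$ and $\chi_2(\gamma)$ has order $p^3$. Let $f_i$ be the idempotent of the Bernstein component of $H_i(E)$ which contains $\sigma(\chi_i)$.

\begin{prop}\label{boundary}
Let $(Z,e)$ be one of the pairs
$$(Z_1\times Q_2,\ f_1e_2),\qquad(Q_1\times Z_2,\ e_1f_2),\qquad(Z_1\times Z_2,\ f_1f_2).$$
Then the map $e\,\HH^j(\Fl\setminus Z)^P\to e\,\HH^j(\Fl)^P$ is bijective for all $j$.
\end{prop}

\pf Let $J\subset G_{\Q_p}$ be the subgroup obtained by replacing $G_i$ with $H_i$ whenever $Z_i$ is a factor of $Z$. The Hodge cocharacter has a conjugate $\mu_J$ which factors through $J$, and $Z$ is the flag variety of $(J,\mu_J)$.

The maps $\HH^j(\Fl\setminus Z)\to\HH^j(\Fl)$ lie in a long exact sequence whose third term is
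$$B^j=\varinjlim_{T\supset Z,\ K_p}H^j\big(Y_K(T)_C\big),$$
where $T$ runs over the quasi-compact open neighbourhoods of $Z$. The groups $J(\Q_p)$ and $P$ act smoothly on all the terms. So it suffices to show that $\gamma$ fixes no non-zero vector of $eB^j$.

We use the $\Ql$-sheaves on v-stacks obtained from Berkovich motives (\cite{Sc2}, \cite{Sc3}; \cite{HM}, \S4). They have six operations. On $\Bun_J$ they agree with the lisse sheaves of \cite{FS}, compatibly with Hecke operators. The theory is finitary: it turns the cofiltered limit $\pi_{HT}^{-1}(Z)=\varprojlim Y_K(T)$ into a direct limit. Hence $B^j$ is the cohomology of $\pi_{HT}^{-1}(Z)_C$ in this theory, by which we mean the $l$-adic realization of the direct image to $\mathrm{Spd}\,C$. (Torsion coefficients would give only an $l$-adic completion of $B^j$, which is not enough.)

By the main theorem of \cite{DHKZ}, there is a Cartesian square
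$$\begin{array}{ccc}
Y_\infty&\longrightarrow&\Fl\\
\downarrow&&\downarrow\\
\mathrm{Igs}&\longrightarrow&\Bun_G ,
\end{array}$$
in which the top arrow is $\pi_{HT}$ and the right arrow is the Beauville-Laszlo map. By base change, $R\pi_{HT!}\Ql$ is the pullback of a complex $\mathcal F$ on $\Bun_G$.

The restriction of the right arrow to $Z$ factors through the Beauville-Laszlo map $Z\to\Bun_J$. Let $\mathcal F_J$ be the pullback of $\mathcal F$ to $\Bun_J$. The variety $Z$ is the fibre, over the trivial bundle, of the Hecke correspondence of $J$ attached to $\mu_J$. Therefore, up to a shift and a Tate twist,
$$B^*=H^*\big(i_1^*\,T_R\,\mathcal F_J\big),$$
compatibly with $J(\Q_p)$ and with inertia. Here $i_1$ is the inclusion of the stratum of trivial bundles, and $T_R$ is the Hecke operator for the minuscule representation $R$ attached to $\mu_J$. It is the tensor product of the standard representations of the two factors of the dual group which are indexed by $\tau_1$ and $\tau_2$.

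We now argue as in \cite{Ks}. Under the spectral action (\cite{FS}, Chapter X), $T_R$ is given by a vector bundle on the stack of parameters, and $\gamma$ acts on it tautologically. By the Cayley-Hamilton theorem, $\gamma$ satisfies its characteristic polynomial on $T_R\mathcal F_J$. The coefficients of this polynomial are excursion operators. On $B^j$ they act through the Bernstein centre of $J(\Q_p)$.

Fargues-Scholze parameters are compatible with products, Weil restriction, parabolic induction, twisting and class field theory (\cite{FS}, Theorem I.9.6). So the coefficients are constant on the components selected by $e$. In the three cases, the roots of the polynomial are
$$\chi_1(\gamma)^{\pm1},\qquad\chi_2(\gamma)^{\pm1},\qquad\chi_1(\gamma)^{\pm1}\chi_2(\gamma)^{\pm1}.$$
None of these is $1$. \epf

\subsection{The slope bound.}

Write $H^j(Y)=\varinjlim_K H^j(Y_{K,\overline\Q})$. This is a semisimple $G(\A_f)$-module.

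\begin{prop}\label{main}
Let $\pi_f$ be an irreducible representation of $G(\A_f)$ whose components at $v_1$ and $v_2$ are large. Suppose that no constituent of $H^{d-1}(Y)$ agrees with $\pi_f$ at almost all places. Then $M=\Hom_{G(\A_f)}(\pi_f,H^d(Y))$ has slopes $\leq d$ as a representation of $\Gamma_E$.
\end{prop}

\pf Take $K^p$ with $\pi_f^{K^p}\neq0$. Let $\mathfrak m$ be the system of Hecke eigenvalues of $\pi_f$ outside a large finite set of places. Apply \ref{hyp} with $\pi_i=\pi_{v_i}$, choosing $P$ to act trivially on $M$ as well.

Since $\pi_{v_i}$ is large, $f_i\pi_{v_i}\neq0$. So there is a non-zero $x\in\pi_f^{K^p}$ fixed by $f_1$ and $f_2$. It is also fixed by $e_1$ and $e_2$. Evaluation at $x$ gives a $\Gamma_E$-equivariant injection $M\to\HH^d(\Fl)^P$.

Put $\Omega_1=U_1\times Q_2$ and $\Omega_2=Q_1\times U_2$. Their intersection is $U$, and their union is the complement of $Z_1\times Z_2$. Write $\HH_0^j(\Omega)$ for the generalized $\mathfrak m$-eigenspace in $f_1f_2\HH^j(\Omega)^P$. Passing from $\HH$ to $\HH_0$ is exact.

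By the third case of Proposition \ref{boundary}, $\HH_0^j(\Omega_1\cup\Omega_2)=\HH^j_0(\Fl)$. This vanishes for $j=d-1$ by hypothesis. So the Mayer-Vietoris sequence gives an exact sequence
$$0\to\HH^d_0(U)\to\HH^d_0(\Omega_1)\oplus\HH^d_0(\Omega_2)\to\HH^d_0(\Fl).$$
By the first case, $M$ lifts uniquely to $f_1e_2\HH^d(\Omega_1)^P$. By uniqueness, the lift is $\Gamma_E$-equivariant, is fixed by $f_2$, and has eigenvalues $\mathfrak m$. The second case gives in the same way a lift to $\HH^d_0(\Omega_2)$. The two lifts have the same image in $\HH_0^d(\Fl)$, so together they embed $M$ in $\HH^d(U)$. Now apply Proposition \ref{cover}. \epf

\section{Ramanujan and Weight-Monodromy for almost regular forms}

Let $\Pi$ be almost regular, let $\rho=\rho_\Pi$ be as in Proposition \ref{congr}, and let $v\nmid l$ be a finite place. We shall show that $\rho$ is pure of weight $0$ at $v$. For this purpose we may make a quadratic base change and assume that $F\neq\Q$.

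\subsection{Choice of the Shimura variety.}

We first add a summand to $\Pi$, so that constant coefficients can be used. Choose $m\geq n+2$ larger than every $a_1$, and put $r=m-n$. At each real place $u$, let $b_{u,1},\dots,b_{u,r}$ be the elements of $\{0,\dots,m-1\}$ which are not among the $a_i$.

Let $\mathcal K$ be the composite of a totally real cyclic extension of $F$ of degree $r$ and a CM quadratic extension of $F$. There is a Hecke character $\theta$ of $\mathcal K$ with $\theta^c=\theta^{-1}$ whose components above each $u$ are the $(z/\bar z)^{b_{u,j}}$. Indeed, take $\theta(x)=\theta_0(x/x^c)$ for a suitable character $\theta_0$ of the compact group of norm one idele classes. Since $r\geq2$, the infinity type shows that no non-trivial element of $Gal(\mathcal K/F)$ fixes $\theta$.

The automorphic induction $\Pi_0$ of $\theta$ to $GL(2r,\A_F)$ is therefore cuspidal \cite{AC}, and it is almost regular. Its Galois representation $\rho_0$ is induced from an algebraic Hecke character of weight $0$, so it is pure of weight $0$ at $v$. The sum $\Pi\boxplus\Pi_0$ has the infinitesimal character of the trivial representation of $SO(2m)$.

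Choose a totally real quadratic extension $F'/F$ in which $v$ splits as $v_1v_2$, and over which $\Pi$ and $\Pi_0$ stay cuspidal. Let $\psi$ be the base change of $\Pi\boxplus\Pi_0$ to $F'$. Let $V_0$ be a quasi-split space over $F$ of dimension $2m$, whose discriminant character is the central character of $\Pi\boxplus\Pi_0$. Fix a real embedding $\tau$ of $F$, with extensions $\tau_1,\tau_2$ to $F'$. Let $V$ be obtained from $V_0$, with signature $(2m-2,2)$ at $\tau_1,\tau_2$ and $(2m,0)$ elsewhere.

We regard $F$ as a subfield of $\overline\Q$ through $\tau$, and choose $\overline\Q\subset\overline\Q_p$ inducing $v$. The assumptions of \ref{setup} then hold, with $E=F_v$.

Next we choose a member of the packet of $\psi$.
\begin{enumerate}
\item At $v_1$ and $v_2$, take the same large representation. It exists by Proposition \ref{large}, because the parameter of a generic unitary representation of a general linear group has slopes in $(-1,1)$.
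\item At the other finite places, take the member with trivial character.
\item At the two real places above each real place of $F$, take the same member.
\end{enumerate}
The characters are normalized by a Whittaker datum for $SO(V_0)$ over $F$. They have order at most $2$, and the non-trivial ones occur in equal pairs. So their product is trivial.

The multiplicity formula now gives an automorphic representation $\pi$ of $G$ with $\pi_{v_1}$ and $\pi_{v_2}$ large. It also shows that every cohomological automorphic representation which agrees with $\pi$ almost everywhere is discrete series at infinity. By Matsushima's formula, these representations contribute only to degree $d$, and
$$M=\Hom_{G(\A_f)}(\pi_f,H^d(Y))\neq0 .$$

Let $L$ be a Galois number field which contains $F'$ and splits the central characters of $\Pi$ and $\Pi_0$. By Propositions \ref{main} and \ref{global}, every irreducible $\Gamma_L$-subquotient of $M$ is pure of weight $d$ at the chosen place above $v$.

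\subsection{The semisimple cohomology.}

We need only the shape of the zeta function at the good places, and no multiplicities.

\begin{prop}\label{zeta}
There are constants $\alpha,\beta$, not both zero, such that the following identity of characters of $\Gamma_L$ holds:
$$\tr\,M(d/2)=\alpha\big((\tr\,\rho)^2+(\tr\,\rho_0)^2\big)+\beta\,\tr\,\rho\ \tr\,\rho_0 .$$
\end{prop}

\pf Choose $K$ with $\pi_f^K\neq0$. Choose a Hecke function $f$ which acts on $H^*(Y_K)$ as the projector to the $\pi_f$-isotypic part. The main theorem of \cite{KSZ} says that, for almost all primes $\mathfrak q$ and all large $k$,
$$\sum_j(-1)^j\,\tr\big(f\times\mathrm{Frob}_{\mathfrak q}^k\,|\,H^j(Y_K)\big)=\sum_{\mathcal H}\iota(G,\mathcal H)\,ST^{\mathcal H}_{ell}(f^{\mathcal H}).$$
The sum is over the elliptic endoscopic groups of $G$. These are the Weil restrictions of quasi-split groups $SO(2a)\times SO(2b)$ with $a+b=m$. The $f^{\mathcal H}$ are the functions of \cite{Ko}, \S7. Their archimedean factors are stable cuspidal at each real place of $F'$.

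For such functions, $ST_{ell}^{\mathcal H}$ equals the stable discrete distribution $S^{\mathcal H}_{disc}$. Indeed, there are at least two real places, so the invariant trace formula reduces to the equality of its elliptic and discrete parts (\cite{Ar1}, Theorem 7.1; \cite{Ar2}, Theorem 5.1). These two parts are stabilized with the same coefficients, and cuspidal functions have stable cuspidal transfers. The assertion follows by induction on $\dim\mathcal H$.

Let $S$ be a finite set of places outside which $f$ is the unit of the spherical Hecke algebra. Only finitely many $\mathcal H$ contribute. For each of them, $S^{\mathcal H}_{disc}$ involves only finitely many systems of Satake parameters outside $S$, since the functions at $S$ and at infinity are fixed. Each system comes from an isobaric representation of $GL(2a)\times GL(2b)$ (\cite{Ar3}, \S3.4).

Multiply $f$ by a spherical function outside $S$ which takes the value $1$ on the systems that transfer to $\psi$, and the value $0$ on the others. This does not change the left side. By the Jacquet-Shalika theorem, only two groups survive on the right. They are the quasi-split form of $G$, with parameter $\psi$, and $SO(2n)\times SO(2r)$, with parameter the base change of $(\Pi,\Pi_0)$.

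Let $\mathfrak q$ be a prime of $L$ of degree one and norm $q$. The Satake transform of the factor of $f^{\mathcal H}$ at $q$ is
$$c\mapsto q^{kd/2}\,\tr\,r_{-\mu}(s\,c^k),$$
where $s$ is the endoscopic element \cite{Ko}. Here $r_{-\mu}$ is the tensor product of the standard representations indexed by $\tau_1$ and $\tau_2$. Put $x=\tr\,\rho(\mathrm{Frob}_{\mathfrak q}^k)$ and $y=\tr\,\rho_0(\mathrm{Frob}_{\mathfrak q}^k)$. We obtain
$$\tr(\mathrm{Frob}_{\mathfrak q}^k\,|\,M)=q^{kd/2}\big(c_1(x+y)^2+c_2(x-y)^2\big),$$
with constants $c_1,c_2$ independent of $\mathfrak q$ and $k$.

Both sides are linear combinations of $k$-th powers of non-zero numbers, so the identity also holds for $k=1$. The Chebotarev theorem gives the proposition, with $\alpha=c_1+c_2$ and $\beta=2(c_1-c_2)$. These are not both zero, because $M\neq0$. \epf

\subsection{Proof of Theorems 1 and 3.}

For a semisimple representation $W$ of $\Gamma_L$, define an element of the group ring $\Z[\R]$ by
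$$s(W)=\sum(\dim B)\,[\text{slope of }B].$$
The sum is over the blocks $B$ of $W$ at the chosen place above $v$. Tensor products of semisimple representations are semisimple, so $s$ is a ring homomorphism on the Grothendieck ring.

We know that $s(\rho_0)=2r$, and that $s$ takes the constant value $\dim M$ on the semisimplification of $M(d/2)$. By Proposition \ref{zeta} and the linear independence of characters,
$$\alpha\,s(\rho)^2+2r\beta\,s(\rho)+4r^2\alpha=\dim M\qquad\text{in }\C[\R].$$
Since $\C[\R]$ is a domain and $(\alpha,\beta)\neq(0,0)$, the element $s(\rho)$ is a constant. That is, all slopes of $\rho$ at $v$ are $0$. This holds for every $\iota$, so $\rho$ is pure of weight $0$ at $v$.

We finish as in Proposition 5 of \cite{Bl}. By purity and Proposition \ref{congr}, the Frobenius weights of $\rec(\Pi_v)$ are integers. Hence its slopes are integers. They lie in $(-1,1)$, because $\Pi_v$ is generic and unitary. So they vanish, and $\Pi_v$ is tempered. Since $l$ can be chosen prime to any given $v$, this proves Theorem 1.

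Two pure Frobenius semisimple Weil-Deligne representations with the same traces are isomorphic (\cite{Bl}, 1.12; \cite{TY}, Lemma 1.4). This proves Theorem 3. \epf

\section{The Weight-Monodromy Conjecture for classical Shimura varieties}

Call a global Galois representation {\em everywhere pure} if it is pure of one and the same weight at all finite places prime to $l$.

\subsection{Forms on classical groups.}

Let $G$ be an inner form of a quasi-split unitary, symplectic or special orthogonal group over $F$, with a compact maximal torus at each real place. Let $\pi$ be a discrete automorphic representation of $G$ with the infinitesimal character of an algebraic representation.

By \cite{Ar3}, \S3.4, and \cite{Sh2}, $\pi$ has a weak transfer $\boxplus_i\,\Sigma_i\boxtimes[d_i]$ to a general linear group. Here $\Sigma_i$ is unitary cuspidal, and $\Sigma\boxtimes[d]$ is the isobaric sum of the $\Sigma|\det|^j$ for $j=\frac{1-d}2,\frac{3-d}2,\dots,\frac{d-1}2$. The transfer is compatible with the infinitesimal characters and with almost all Satake parameters.

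\begin{prop}\label{classical}
Each $\Sigma_i$ is tempered at all finite places. The transfer of $\pi$, twisted by $|\det|^{1/2}$ if necessary, corresponds at almost all places to a direct sum of irreducible, everywhere pure Galois representations.
\end{prop}

\pf The entries of the infinitesimal character of the transfer all lie in $\Z$, or all lie in $\frac12+\Z$. At each place they are distinct, except that $0$ may occur twice when $G$ is even orthogonal.

By strong multiplicity one, the transfer is stable under duality (conjugate duality in the unitary case). This operation preserves the infinitesimal character of $\Sigma_i$, since $\Sigma_i$ is unitary and the entries are real. So each $\Sigma_i$ is either (conjugate) self-dual or a character of finite order. By the regular case and Theorems 1 and 3, it remains to show that a $\Sigma_i$ which is not regular is almost regular.

For such an $i$, the group $G$ is even orthogonal, $d_i=1$, and $\Sigma_i$ has the entry $0$ twice at some place. The entries of $\Sigma_i$ are symmetric, so its rank is even. By Clozel's purity lemma (\cite{Cl}, Lemme 4.9), all the $\Sigma_j$ are tempered at infinity. Thus at a real place, the parameter of $\Sigma_i$ is a sum of distinct $I(a)$ with integers $a>0$, and possibly of two characters $\epsilon,\epsilon'$ of order at most $2$.

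Suppose that these characters occur. All the other summands of the Arthur parameter at that place have the form $I(a)\boxtimes[d]$ with $2a+d$ odd, and such a summand has determinant $\mathrm{sgn}^d$. The total determinant is the discriminant character of $G$. This is $\mathrm{sgn}^{\mathrm{rank}\,G}$, because there is a compact maximal torus. Hence $\epsilon\epsilon'=\mathrm{sgn}$, that is, $\epsilon\oplus\epsilon'=I(0)$. \epf

\subsection{Interior cohomology.}

Call an irreducible Galois representation $W$ {\em balanced} if $W\otimes W^\vee$ is everywhere pure of weight $0$. In that case, at each place prime to $l$, all the slopes of $W$ are equal.

Let $(G,X)$ be a classical datum whose centre has the same split rank over $\Q$ and over $\R$. Algebraic representations of $G$ then define $l$-adic sheaves $\mathcal V$ on $Sh_K$, which we call automorphic. Write $H^*_!$ for the image of $H^*_c$ in $H^*$. The use of the congruence relation in the next proof is in the spirit of \cite{Ne}.

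\begin{prop}\label{interior}
Over a sufficiently large number field $L$, every irreducible subquotient $W$ of $H^*_!(Sh_{K,\overline\Q},\mathcal V)$ is balanced.
\end{prop}

\pf We may assume that $\mathcal V$ is irreducible and that $K$ is small. We may also assume that the centre $Z$ of $G$ is connected. To arrange this, replace $G$ by $(G\times T)/Z$, where $T$ is a maximal torus which is compact modulo $Z$ over $\R$, and extend the representation defining $\mathcal V$.

The representation $W$ occurs in a generalized eigenspace of the spherical Hecke operators. Since the cohomology is interior, the eigenvalues are those of a cohomological discrete automorphic representation $\pi$.

The Eichler-Shimura relation (\cite{DHKZ}, \S1.4) says that Frobenius at a hyperspecial prime satisfies the Hecke polynomial on cohomology with constant torsion coefficients. Apply it at levels which trivialize $\mathcal V$ modulo $l^k$, and use the Hochschild-Serre spectral sequence. It follows that a fixed power of the relation holds with coefficients in $\mathcal V$. Consequently, at almost all degree one primes of $L$, the Frobenius eigenvalues on $W\otimes W^\vee$ are ratios of weights of $r_{-\mu}$, evaluated at the Satake parameter of $\pi$. Such a ratio is a product of at most $t$ roots, for some $t$ depending only on $(G,X)$.

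Pull back the forms in $\pi$ to the groups $G_i$ which appear in the definition of a classical datum. They remain square-integrable, so we obtain discrete cohomological representations with compatible Satake parameters. If $G_i$ is special unitary, extend the representation to a discrete one of the unitary group. This is possible because the quotient torus has compact adelic quotient. The infinitesimal character remains algebraic, since the centre is compact at infinity.

Proposition \ref{classical} gives Galois representations $\rho_i$. Take $L$ Galois over $\Q$ and large. Let $\varrho$ be the $t$-th tensor power of the sum of all the $\Gamma_\Q$-conjugates of the $(\rho_i\otimes\rho_i^\vee)|_{\Gamma_L}$. Then $\varrho$ is a direct sum of irreducible, everywhere pure representations. At a set of primes of density one, each Frobenius eigenvalue on $W\otimes W^\vee$ is also an eigenvalue on $\varrho$.

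Let $\mathcal G$ be the Zariski closure of the image of $\Gamma_L$ in $GL(\varrho)\times GL(W\otimes W^\vee)$. It is reductive. The condition on eigenvalues is Zariski closed, so it holds on all of $\mathcal G$. Hence the kernel of $\mathcal G\to GL(\varrho)$ consists of unipotent elements. It is normal, so it is trivial.

Thus $\varrho$ is a faithful self-dual representation of $\mathcal G$, and $W\otimes W^\vee$ is a direct summand of a sum of its tensor powers. So $\mathrm{End}(W)$ is a direct sum of everywhere pure representations, and the weights grade it as an algebra. The part of positive weight is a nilpotent subalgebra stable under $\Gamma_L$. Its common kernel in $W$ is non-zero and stable, so it is all of $W$. Hence there are no positive weights, and by duality there are no negative ones. \epf

\subsection{Proof of Theorem 2.}

The assertion can be checked over a finite extension, on connected components, and after shrinking the level. By the definition of abelian type, we may therefore assume that $G$ is the quotient of a group of Hodge type by a finite central subgroup. Then Proposition \ref{interior} applies to $G$.

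The boundary strata of the Baily-Borel compactification are finite quotients of Shimura varieties of smaller dimension. Their data are again classical, and they satisfy the same condition on the centre. Let $j$ be the inclusion of the open stratum. Pink's theorem \cite{Pi} says that the sheaves $R^ij_*\mathcal V$ restrict to automorphic sheaves on these smaller Shimura varieties.

We claim that, over a large enough number field, all irreducible subquotients of $H^*_c(Sh_{K,\overline\Q},\mathcal V)$ are balanced. Such a subquotient occurs either in the interior cohomology or in the cohomology of the boundary with coefficients in $Rj_*\mathcal V$. The first case is Proposition \ref{interior}. In the second case, by Pink's theorem, it occurs in the compactly supported cohomology of a smaller Shimura variety with automorphic coefficients. The claim follows by induction on the dimension.

The intersection complex is built by successive direct images and truncations. By Pink's theorem, applied to each stratum in turn, its cohomology sheaves on the strata are successive extensions of automorphic sheaves. So by the claim, every irreducible subquotient $W$ of the intersection cohomology $IH^i$ is balanced.

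By the decomposition theorem, $IH^i$ is a subquotient of $H^i$ of a projective resolution. So Proposition \ref{global}(i) shows that the single slope of $W$ at each place is $i$. Thus $IH^i$ is a successive extension of representations which are pure of weight $i$ at every finite place prime to $l$. By Proposition \ref{slopes}, it is itself pure of weight $i$ at these places. \epf

\end{document}
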